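\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{subsection}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{A Grushin problem for Fourier's law in anharmonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}

\medskip
A Grushin problem reduces the inversion of an operator to that of a Schur complement acting on fewer variables. Nier, Sang and White used this reduction, together with the reversal of the momenta, to compare Bismut's hypoelliptic Laplacian with a Witten Laplacian. We carry it out for an anharmonic crystal of side $N$ placed between two heat baths, whose momenta are randomly flipped and exchanged. In every dimension we prove that the relaxation time is of order $N^2$ and that Fourier's law holds in the stationary state: the linear response conductivity of the finite crystal converges to the Green--Kubo conductivity, and the temperature profile becomes affine. The potentials are uniformly convex with bounded derivatives of order two and higher, and no parameter is assumed small. For oscillators with an energy conserving noise, such a result was known only for harmonic interactions.

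\tableofcontents

\section{Introduction}

\subsection{Problem and motivations}

Hold two opposite faces of a crystal of side $N$ at the temperatures $T$ and $T+\delta$, and let $J_N(\delta)$ be the stationary energy flux per unit area. In the formulation of Bonetto, Lebowitz and Rey-Bellet \cite{BLR}, the problem of Fourier's law is to show that
\[
\kappa=-\lim_{N\to\infty}\ \lim_{\delta\to0}\ \frac{N J_N(\delta)}{\delta}
\]
exists in $(0,\infty)$ and agrees with the Green--Kubo formula. Here time goes to infinity before the volume does, while in the Green--Kubo formula the order is the opposite. When the bulk dynamics is deterministic, nothing of this kind is within reach. A standard intermediate problem is to add random collisions which act on the momenta only and conserve the energy. The situation is then as follows.

\begin{itemize}
\item For harmonic interactions the second moments obey closed equations. Fourier's law was proved by Bernardin and Olla for chains with a conservative noise \cite{BO05,BO11}, after the work \cite{BLL} on self-consistent reservoirs. The recent diffusive limits \cite{KOS,LW} also concern harmonic chains.
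\item For anharmonic interactions, the Green--Kubo integral is known to converge with self-consistent reservoirs \cite{BLLO} and with velocity flips \cite{BO11}. In \cite{BO11} the stationary state is constructed, but even the order $1/N$ of its flux is left open. Related conjectures are stated in \cite[Section~6]{KLOS}.
\item Olla and Sasada \cite{OS} obtained the equilibrium energy fluctuations of a weakly anharmonic chain by Varadhan's method \cite{Va}. Their noise also moves the positions, because that method needs a spectral gap for the noise and a sector condition. The review \cite{Ol} discusses this restriction and the additional difficulty of stationary states. A weak coupling limit is treated in \cite{LO}.
\item At fixed $N$, stationary states of anharmonic networks are studied in \cite{EPR,CEHR}. Without bulk noise, the dependence of the relaxation rate on $N$ is known for harmonic networks \cite{BM}, and is bounded in \cite{Me} for an anharmonicity that vanishes as $N\to\infty$.
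\end{itemize}

We solve the problem for anharmonic crystals whose momenta are flipped and exchanged. The starting point is the method of Nier, Sang and White \cite{NSW}, which follows Ren and Tao \cite{ReTa}. They eliminate the momenta by a Grushin problem, which leaves a Witten Laplacian in the positions. They also use spectral truncations of an auxiliary elliptic operator, and the PT-symmetry given by $p\mapsto-p$.

All three tools have a role here. The Grushin problem gives the sharp bound $O(N^2)$ for the inverse of the generator, which allows infinite time at fixed $N$. The PT-symmetry gives approximate correctors for the infinite crystal. A logarithmic truncation of a weighted Witten Laplacian localizes these correctors inside the finite crystal, although the noise controls none of their derivatives.

\subsection{Main result and comments}

Let $d\ge1$ and $\Lambda=\{1,\dots,N\}^d$. Denote by $n_1,\dots,n_d$ the unit vectors and by $\tau_x$ the translations. The energy is $H=\sum_{x\in\Lambda}e_x$, where
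\[
e_x=\frac{p_x^2}{2}+W(q_x)+\frac12\sum_{y\in\Lambda,\ |y-x|=1}V(q_y-q_x),\qquad (q_x,p_x)\in\mathbb R^2 .
\]
We assume that $V$ and $W$ are smooth and even, and that
\begin{equation}\label{hyp}
\inf V''>0,\qquad \inf W''>0,\qquad V^{(k)},W^{(k)}\in L^\infty(\mathbb R)\quad\text{for all }k\ge2 .
\end{equation}
An example is $V(r)=r^2/2+\beta\sqrt{1+r^2}$ and $W(q)=q^2/2+\beta'\log\cosh q$, with any $\beta,\beta'\ge0$.

For a site $x$, let $s_x$ be the flip $p_x\mapsto-p_x$. For a nearest neighbour bond $b=\{x,y\}$, let $s_b$ be the exchange of $p_x$ and $p_y$. We write $\alpha$ for a site or a bond and set $D_\alpha=s_\alpha-1$. The rate $\gamma_\alpha$ equals $\gamma$ for sites and $\gamma'$ for bonds. Put
\[
A=\sum_xA_x,\qquad A_x=p_x\partial_{q_x}-(\partial_{q_x}H)\,\partial_{p_x},\qquad S=\sum_\alpha\gamma_\alpha D_\alpha .
\]
Langevin baths act on $F=F_-\cup F_+$, where $F_-=\{x_1=1\}$ and $F_+=\{x_1=N\}$. The generator is
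\[
L_{N,\delta}=A+S+\gamma_0\sum_{x\in F}\big(T\partial_{p_x}^2-p_x\partial_{p_x}\big)+\delta\gamma_0\sum_{x\in F_+}\partial_{p_x}^2 .
\]
The Gibbs measure $\mu_N\propto e^{-H/T}$ is invariant for $L_N=L_{N,0}$.

The energy current from $x$ to $x+n_i$ is
\begin{equation}\label{current}
\tau_xj^i-\frac{\gamma'}2\big(p_{x+n_i}^2-p_x^2\big),\qquad j^i=-\frac12(p_0+p_{n_i})\,V'(q_{n_i}-q_0).
\end{equation}
In a stationary state, the mean current between two consecutive layers $\{x_1=\mathrm{const}\}$ does not depend on the layers. Divided by $N^{d-1}$, it defines $J_N(\delta)$.

Let $\mu$ be the Gibbs measure of the infinite crystal and $L=A+S$ its generator. Let $\cC$ be the space of smooth functions of finitely many variables all of whose derivatives have polynomial growth, and set $\lla f,g\rra=\sum_{x\in\mathbb Z^d}\Cov_\mu(f,\tau_xg)$. The Green--Kubo conductivity is
\begin{equation}\label{GK}
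\kappa=\frac{\gamma'}2+\frac{\sigma}{T^2},\qquad
\sigma=\lim_{z\downarrow0}\int_0^\infty e^{-zt}\lla j^1,e^{tL}j^1\rra\,dt .
\end{equation}
The limit exists in $[0,\infty)$ by Proposition~\ref{pr:GK}, so that $0<\kappa<\infty$.

\begin{theorem}\label{th:main}
Assume \eqref{hyp}, and let $d\ge1$ and $T,\gamma,\gamma',\gamma_0>0$ be arbitrary.
\begin{description}
\item[a)] On the space $L^2_0(\mu_N)$ of centred functions,
\[
1-\frac{C\sqrt t}{N}\le\|e^{tL_N}\|\le e^{\pi/2}\,e^{-t/(CN^2)}\qquad(t\ge0),
\]
with $C$ independent of $N$.
\item[b)] For each $N$ and small $|\delta|$, there is a unique invariant probability measure $\mu_{N,\delta}$. Its density is an analytic function of $\delta$ with values in $L^2(\mu_N)$. Fourier's law holds with the conductivity \eqref{GK}:
\[
\lim_{N\to\infty}\ \lim_{\delta\to0}\ \frac{NJ_N(\delta)}{\delta}=-\kappa .
\]
\item[c)] The temperature response $\theta_x=\partial_\delta\,\mu_{N,\delta}(p_x^2)|_{\delta=0}$ satisfies $N^{-d}\sum_{x\in\Lambda}|\theta_x-x_1/N|^2\to0$. More generally, for $f\in\cC$ and every compact $\Omega\subset(0,1)^d$,
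\[
N^{-d}\sum_{x\in N\Omega}\Big|\,\partial_\delta\,\mu_{N,\delta}(\tau_xf)|_{\delta=0}-\frac{x_1}{N}\,\frac{\lla e_0,f\rra}{T^2}\Big|^2\longrightarrow0 .
\]
\end{description}
\end{theorem}

In dimension one the pinning can be removed.

\begin{theorem}\label{th:unp}
Let $d=1$ and $W=0$. Use the variables $p_1,\dots,p_N$ and $r_x=q_{x+1}-q_x$, with $H=\sum_xp_x^2/2+\sum_{x<N}V(r_x)$. If $V$ is smooth and satisfies \eqref{hyp}, without necessarily being even, then all the conclusions of Theorem~\ref{th:main} hold.
\end{theorem}

\noindent\textbf{Comments:}
\begin{itemize}
\item The quantity $T^{-2}\lla e_0,f\rra$ is the derivative of $\mu(f)$ with respect to the temperature. Thus \textbf{c)} is local equilibrium at first order in $\delta$.
\item Theorem~\ref{th:unp} concerns the chain of \cite{BO11} with exchanges added. A linear term in $V$ represents equal tensions applied at the two ends.
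\item The Dirichlet form of the noise vanishes on every function of $q$. So the spectral gap and the sector condition used in \cite{OS} both fail here.
\item The rate $\gamma'$ may be arbitrarily small, but Lemma~\ref{le:perp} needs $\gamma'>0$. We do not treat flips alone, quartic potentials, or a temperature difference that stays fixed as $N\to\infty$.
\end{itemize}

\subsection{Outline of the article}

Section~\ref{s:frame} collects estimates on the Gibbs measures and the generators, and constructs the approximate correctors. Section~\ref{s:gru} treats the Grushin problem. It proves Theorem~\ref{th:main}~\textbf{a)} and bounds the first order term of the stationary state. Section~\ref{s:trunc} introduces the truncation and uses it to compare the finite and infinite crystals. Section~\ref{s:cons} proves local equilibrium and identifies the current by Tartar's method of oscillating test functions \cite{Ta}.

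\section{Framework}\label{s:frame}

We write $X\lesssim Y$ for $X\le CY$ with $C$ independent of $N$. Unlabelled norms and scalar products are those of $L^2(\mu_N)$. Functions are real except in Subsection~\ref{ss:res}. We set $\nabla_x=(\partial_{q_x},\partial_{p_x})$, with adjoint $\nabla_x^*=-\nabla_x+T^{-1}\nabla_xH$. The $\sigma$-algebra of the variables in $D$ is $\cF_D$, and $B(x,n)$ is the Euclidean ball in $\mathbb Z^d$.

\subsection{The Gibbs measures}

The Hessian of $H$ is bounded, uniformly positive, and couples only neighbouring sites. The Helffer--Sj\"ostrand formula \cite{HS} and conjugation by an exponential weight give $m>0$ such that
\begin{equation}\label{HS}
|\Cov_\nu(f,g)|\lesssim\sum_{x,y}e^{-m|x-y|}\,\|\nabla_xf\|_{L^2(\nu)}\|\nabla_yg\|_{L^2(\nu)} .
\end{equation}
Here $\nu$ may be $\mu_N$, its local limit $\mu$ in the bulk, or either of them conditioned on the variables in a set of sites. In particular all these measures satisfy a uniform Poincar\'e inequality.

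We also use the following consequences of convexity \cite{BL}. All moments of $(q_x,p_x)$ under $\mu_N$ and $\mu$ are uniformly bounded. Every marginal has an even density $e^{-U}$ with $c\le\operatorname{Hess}U\le C$. Integration by parts with $q\cdot\nabla_qH\ge c|q|^2$ gives
\begin{equation}\label{unc}
\big\||q|f\big\|^2\lesssim\sum_x\|\partial_{q_x}f\|^2+N^d\|f\|^2 .
\end{equation}

Fix $a\in(0,m/2]$ so small that
\begin{equation}\label{CT}
\sum_{x,y}\omega_x\,\xi_x\cdot(\nabla_x\nabla_yH)\,\xi_y\ge c\sum_x\omega_x|\xi_x|^2
\end{equation}
for every positive weight with $|\log(\omega_x/\omega_y)|\le3a$ on neighbouring sites. This is possible because conjugation by $\omega^{1/2}$ changes the Hessian by $O(a)$.

\begin{lemma}\label{le:gibbs}
The first two statements hold for both $\mu_N$ and $\mu$.
\begin{description}
\item[i)] If $f$ and $g$ depend on finite sets $D$ and $D'$, then $|\Cov(f,g)|\lesssim|D||D'|e^{-m\operatorname{dist}(D,D')}\|f\|\|g\|$.
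\item[ii)] If $f_x$ is $\cF_{B(x,n)}$-measurable, $n\ge1$, then $\Var(\sum_xf_x)\lesssim n^d\sum_x\Var f_x$. Hence, for centred $v$,
\begin{equation}\label{bessel}
\sum_x\langle v,f_x\rangle^2\lesssim n^d\|v\|^2\sup_x\Var f_x .
\end{equation}
\item[iii)] Let $B\subset\Lambda$ be at distance $R$ from the outermost layer $\partial\Lambda$ of $\Lambda$. Let $\rho$ be the density of $\mu_N$ with respect to $\mu$ on $\cF_B$. Then $\rho$ depends only on the positions at the inner boundary of $B$, and
\[
|\nabla\log\rho|\lesssim N^Ce^{-mR}(1+|q_B|),\qquad \|\rho^{1/2}-1\|_{L^2(\mu)}\lesssim N^Ce^{-mR}.
\]
\end{description}
\end{lemma}

\begin{proof}
\textbf{i)} We may assume that the distance is at least $3$. The function $\hat f=E[f|\cF_{D^c}]$ depends only on the outer boundary of $D$. Its derivative $\partial_{q_y}\hat f=-T^{-1}\Cov(f,\partial_{q_y}H|\cF_{D^c})$ has norm $\lesssim\|f\|$. Define $\hat g$ in the same way. Then $\Cov(f,g)=\Cov(\hat f,\hat g)$, and \eqref{HS} applies.

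\textbf{ii)} Use Cauchy--Schwarz when $|x-y|\le3n$, and \textbf{i)} otherwise. Duality gives \eqref{bessel}.

\textbf{iii)} The first assertion is the Markov property. Next, $-T\partial_{q_x}\log\rho$ is the difference between the expectations of $\partial_{q_x}H$ given $q_B$ under the two measures. Both are averages over $q_{\partial\Lambda}$ of the same function $E[\partial_{q_x}H|q_B,q_{\partial\Lambda}]$. The derivatives of this function in $q_{\partial\Lambda}$ are covariances, and are $O(e^{-mR})$ by \eqref{HS}. Also by \eqref{HS}, the conditional mean of $q_y$ is uniformly Lipschitz in $q_B$ and its conditional variance is bounded. Thus $E[|q_y|\,|\,q_B]\lesssim1+|q_B|$, and the gradient bound follows. Finally
\[
\|\rho^{1/2}-1\|_{L^2(\mu)}^2\le2\Var_\mu(\rho^{1/2})\lesssim\mu_N(|\nabla\log\rho|^2).\qedhere
\]
\end{proof}

\subsection{The generator of the open crystal}

The drift has bounded derivatives of all positive orders, the Brownian noise is additive, and the jumps are linear isometries. The Markov semigroup of $L_{N,\delta}$ therefore preserves $\cC$, and $\cC$ is a core for $L_N$ in $L^2(\mu_N)$.

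Let $\cR$ be the reversal of all momenta, and write $f^\pm=(f\pm\cR f)/2$. We have the PT-symmetry $L_N^*=\cR L_N\cR$. On the domain of $L_N$,
\[
-\operatorname{Re}\langle f,L_Nf\rangle=\cE(f):=\frac12\sum_\alpha\gamma_\alpha\|D_\alpha f\|^2+\gamma_0T\sum_{x\in F}\|\partial_{p_x}f\|^2 ,
\]
and the same holds for $L_N^*$. We set $\|f\|_{-1}=\sup\{|\langle f,g\rangle|:g\in\cC,\ \cE(g)\le1\}$.

Decomposing $f$ according to its parity in each momentum, and using the Gaussian Poincar\'e inequality, we get
\begin{equation}\label{odd}
\|f^-\|^2\le\frac14\sum_x\|D_xf\|^2,\qquad \|D_\alpha f\|^2\lesssim\sum_{x\in\alpha}\|\partial_{p_x}f\|^2 .
\end{equation}
Since the Hessian of $H$ is bounded,
\begin{equation}\label{comm}
\|[\nabla_x,A]f\|+\|[\nabla_x,S]f\|\lesssim\sum_{|y-x|\le1}\|\nabla_yf\| .
\end{equation}

For $\psi:\Lambda\to\mathbb R$, put $d_i\psi_x=\psi_{x+n_i}-\psi_x$ and $\Phi[\psi]=T^{-2}\sum_x\psi_x(e_x-\mu_N(e_x))$. Then $\langle\Phi[\psi],p_x^2\rangle=\psi_x$ and
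\begin{equation}\label{LPhi}
T^2L_N^*\Phi[\psi]=-\sum_{x,i}d_i\psi_x\,\tau_x\hat\jmath^{\,i}-\gamma_0\sum_{x\in F}\psi_x(p_x^2-T),\qquad
\hat\jmath^{\,i}=j^i+\frac{\gamma'}2(p_{n_i}^2-p_0^2).
\end{equation}
Sums over $(x,i)$ run over the bonds of $\Lambda$. The function $j^i$ is odd, $p_y^2-p_x^2=D_{\{x,y\}}p_x^2$, and $p_x^2-T=T\partial_{p_x}^*p_x$. Consequently
\begin{equation}\label{source}
f=\sum_{x,i}c_{x,i}\tau_x\hat\jmath^{\,i}+\sum_{x\in F}c_x(p_x^2-T)\quad\Longrightarrow\quad\|f\|+\|f\|_{-1}\lesssim\|c\|_{\ell^2}.
\end{equation}

\subsection{The infinite crystal and its correctors}

Let $\cH$ be the Hilbert space obtained from $\cC$ with the form $\lla\cdot,\cdot\rra$. Constants and discrete gradients vanish in $\cH$. By Lemma~\ref{le:gibbs}, every $\cF_{B(x,n)}$-measurable $f\in L^2(\mu)$ defines an element of $\cH$, with
\begin{equation}\label{Hnorm}
\|f\|_\cH\lesssim n^{d/2}\|f\|_{L^2(\mu)} .
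\end{equation}
For $f,g\in\cC$ set $(f,g)_1=-\lla f,Sg\rra$. With the formal sum $\Gamma_f=\sum_x\tau_xf$,
\[
|f|_1^2=(f,f)_1=\frac12\sum_\alpha\gamma_\alpha\|D_\alpha\Gamma_f\|^2_{L^2(\mu)},
\]
where $\alpha$ runs over the site $0$ and the bonds $\{0,n_i\}$. Applying \eqref{odd} to sums of translates of $f$ over large cubes gives $\|f^-\|_\cH\lesssim|f|_1$.

\begin{proposition}\label{pr:GK}
The closure of $L|_\cC$ generates a contraction semigroup on $\cH$, which is the limit of the finite volume dynamics. The limit $\sigma$ in \eqref{GK} exists in $[0,\infty)$. For each $i$ there is a sequence $g_N\in\cC$, Cauchy for $|\cdot|_1$, such that
\begin{equation}\label{corr}
\|g_N\|_\cH=o(N),\qquad\|j^i+Lg_N\|_\cH=o(N^{-1}),\qquad\lla j^l,g_N\rra\to\sigma\,\mathbf 1_{l=i}.
\end{equation}
\end{proposition}

The first step of the proof is a propagation bound of the type of \cite{MPPT}. The second is the parity argument of \cite{BO11}.

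\begin{proof}
\textbf{1)} Let $L^n$ retain the terms $A_x$ and $\gamma_\alpha D_\alpha$ indexed inside $B(0,n)$. For $f\in\cC$, the function $f^n_t=e^{tL^n}f$ belongs to $\cC$. By \eqref{comm} and Gronwall's lemma,
\[
\sum_xe^{2|x|}\|\nabla_xf_t^n\|^2_{L^2(\mu)}\le C_fe^{2Ct}.
\]
Thus $\|f_t^n\|_\cH\le C_fe^{Ct}$ by \eqref{HS}. The function $(L-L^n)f_t^n$ is a sum of terms $p_y\partial_{q_y}f_t^n$ with $y\notin B(0,n)$, and of terms $\gamma'D_bf_t^n$ with $b$ crossing the boundary. By \eqref{odd} and \eqref{Hnorm}, its norm in $\cH$ is at most $C_fn^Ce^{Ct-n}$.

For $z>C$, apply $z-L$ to $\int_0^{t_0}e^{-zt}f_t^n\,dt$. The result tends to $f$ as $n\to\infty$ and then $t_0\to\infty$. So $(z-L)\cC$ is dense. Since $L$ is dissipative, the Lumer--Phillips theorem applies. Duhamel's formula gives $f_t^n\to e^{tL}f$.

\textbf{2)} The identities
\[
\lla f,Lg\rra+\lla Lf,g\rra=-2(f,g)_1,\qquad\lla\cR f,Lg\rra=\lla\cR Lf,g\rra
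\]
extend from $\cC$ to the domain of the closure. Put $G_z=(z-L)^{-1}j^i$ and $\sigma_z=\lla j^i,G_z\rra$. Apply both identities to $G_z$ and $G_y$, and add the results. As $\cR j^i=-j^i$, we obtain
\begin{equation}\label{PT}
\sigma_z=(G_z,G_y)_1+z\lla G_z^+,G_y^+\rra+y\lla G_z^-,G_y^-\rra .
\end{equation}
For $y=z$ this reads $\sigma_z=|G_z|_1^2+z\|G_z\|_\cH^2$. Since $\sigma_z\lesssim\|G_z^-\|_\cH\lesssim|G_z|_1$, all these quantities are bounded.

Take $z\to0$ along a sequence for which $\sigma_z\to\sigma$ and $G_z\rightharpoonup G$ in the completion for $|\cdot|_1$. Then \eqref{PT} gives $\sigma=(G,G_y)_1+O(y)$. Hence $\sigma=(G,G')_1$ for every weak limit point $G'$, and in particular $\sigma=|G|_1^2$. Exchanging the roles of $G$ and $G'$ gives $|G-G'|_1=0$. It follows that $\sigma_z\to\sigma$, $|G_z-G|_1\to0$ and $z\|G_z\|_\cH^2\to0$.

By the lattice symmetries, $\sigma_z$ does not depend on $i$, and $\lla j^l,G_z\rra=0$ for $l\ne i$. Finally choose $g_N\in\cC$ within $N^{-2}$ of $G_{N^{-2}}$ in the graph norm.
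\end{proof}

\section{The Grushin problem}\label{s:gru}

\subsection{Resolvent estimates}\label{ss:res}

Let $P=-L_N$ on $L_0^2(\mu_N)$. Let $\Pi$ be the integration over all momenta, and $\Pi_\perp=1-\Pi$. The Grushin problem attached to $\Pi$ (see \cite{SZ,NSW}) consists in inverting the block $\Pi_\perp(P-z)\Pi_\perp$, and then the Schur complement
\[
-z+\Pi A^*\big(\Pi_\perp(P-z)\Pi_\perp\big)^{-1}A\Pi .
\]
The latter is modelled on the Witten Laplacian $\Delta=\Pi A^*A\Pi=T\sum_x\partial_{q_x}^*\partial_{q_x}$. We perform both inversions in the form of a priori estimates, so that these operators need not be given domains. Dimension-free bounds for such a Schur complement, with friction on every momentum, are due to Bernard, Fathi, Levitt and Stoltz \cite{BFLS}.

\begin{proposition}\label{pr:res}
For every $\lambda\in\mathbb R$, the operator $P-i\lambda$ is invertible on $L^2_0(\mu_N)$. If $(P-i\lambda)v=f$, then
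\[
\|v\|\lesssim N^2\|f\|,\qquad N^{-1}\|v\|+\cE(v)^{1/2}\lesssim\|f\|_{-1},
\]
uniformly in $\lambda$. The same holds for $P^*$.
\end{proposition}

The first block is handled by a moving particle argument, as in \cite{GPV}.

\begin{lemma}\label{le:perp}
For $v\in\cC$, we have $\|\Pi_\perp v\|^2\lesssim N^2\cE(v)$.
\end{lemma}

\begin{proof}
Let $\Pi_x$ be the integration over $p_x$, and let $\bar x=(1,x_2,\dots,x_d)$. The product of the exchanges along the segment $[\bar x,x]$ is a unitary operator which conjugates $\Pi_x$ to $\Pi_{\bar x}$. Telescoping this product gives
\[
\|(1-\Pi_x)v\|\le\|(1-\Pi_{\bar x})v\|+\sum_{b\subset[\bar x,x]}\|D_bv\| .
\]
The first term on the right is $\lesssim\|\partial_{p_{\bar x}}v\|$. Square, use Cauchy--Schwarz, and sum over $x$. The result follows from $\|\Pi_\perp v\|^2\le\sum_x\|(1-\Pi_x)v\|^2$.
\end{proof}

\begin{lemma}\label{le:schur}
If $v\in\cC$ is centred and $f=(P-i\lambda)v$, then $\|\Pi v\|\lesssim\|\Pi_\perp v\|+\min(\|f\|,\|f\|_{-1})$.
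\end{lemma}

\begin{proof}
Let $g=g(q)\in\cC$ be centred. Put $\psi=(\Delta+\lambda^2)g$ and $\zeta=(A+i\lambda)g$. Let $S_N=L_N-A$ be the symmetric part of the generator. Then
\begin{equation}\label{test}
(P-i\lambda)^*\zeta=-\psi+\big(\Pi_\perp A^2g+2i\lambda Ag-S_NAg\big),
\end{equation}
and the expression in parentheses lies in the range of $\Pi_\perp$.

We have $\|Ag\|^2=\langle g,\Delta g\rangle$, and $\Delta\ge c$ on centred functions. The spectral theorem gives $\|\zeta\|+(1+|\lambda|)\|Ag\|\lesssim\|\psi\|$. The function $Ag$ is linear in $p$, and $S_N$ is uniformly bounded on such functions. Thus $\|S_NAg\|+\cE(\zeta)^{1/2}\lesssim\|\psi\|$. Gaussian integration and Bochner's formula for the convex function $H$ give
\[
\|\Pi_\perp A^2g\|^2=2T^2\sum_{x,y}\|\partial_{q_x}\partial_{q_y}g\|^2\le2\|\Delta g\|^2\le2\|\psi\|^2 .
\]
Pairing \eqref{test} with $v$ therefore yields
\[
|\langle\psi,v\rangle|\lesssim\|\psi\|\big(\|\Pi_\perp v\|+\min(\|f\|,\|f\|_{-1})\big).
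\]
The functions $\psi$ are dense among the centred functions of $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:res} and of Theorem~\ref{th:main}~\textbf{a)}]
The two lemmas give
\[
\|v\|\lesssim N\cE(v)^{1/2}+\min(\|f\|,\|f\|_{-1}).
\]
Together with $\cE(v)=\operatorname{Re}\langle v,f\rangle$, this proves both estimates on the core $\cC$, hence on the domain. They also hold for $P^*=\cR P\cR$, so $P-i\lambda$ is onto.

Wei's theorem \cite[Theorem~1.3]{Wei} states that a maximal accretive operator with $\|(P-i\lambda)v\|\ge\Psi\|v\|$ for all real $\lambda$ satisfies $\|e^{-tP}\|\le e^{\pi/2-t\Psi}$. This gives the upper bound in \textbf{a)}.

For the lower bound, let $\Phi=\Phi[\psi]$ with $\psi_x=\psi_0(x_1/N)$ and $0\ne\psi_0\in C_c^\infty(0,1)$. Then $\|\Phi\|^2\gtrsim N^d$, while $k=L_N^*\Phi$ satisfies $\|k\|_{-1}^2\lesssim N^{d-2}$ by \eqref{LPhi} and \eqref{source}. The function $y=e^{tL_N^*}\Phi-\Phi$ solves $y'=L_N^*y+k$. Hence
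\[
\frac{d}{dt}\|y\|^2\le-2\cE(y)+2\|k\|_{-1}\cE(y)^{1/2}\le\|k\|_{-1}^2 ,
\]
and $\|y\|\lesssim\sqrt t\,N^{-1}\|\Phi\|$.
\end{proof}

\subsection{The stationary state at first order}

\begin{proposition}\label{pr:ness}
For fixed $N$ and small $|\delta|$, the process has a unique invariant probability measure. Its density $1+\delta u+O(\delta^2)$ is analytic in $L^2(\mu_N)$, and
\[
P^*u=\gamma_0T^{-2}\sum_{x\in F_+}(p_x^2-T).
\]
\end{proposition}

\begin{proof}
We first show that two invariant probability measures cannot be mutually singular, by the control argument of \cite{EPR,CEHR}. Consider the diffusion obtained by removing the jumps. It satisfies H\"ormander's condition: starting from $\partial_{p_x}$, $x\in F_-$, brackets with the drift produce $\partial_{q_x}$, then $V''\partial_{p_{x+n_1}}$ modulo earlier fields, and so on.

It is also controllable. Prescribe a smooth path for the positions of the layer $x_1=N$, with zero control on $F_+$. Since $V'$ is a diffeomorphism of $\mathbb R$, the equations of motion determine in turn the layers $N-1,\dots,1$, and then the control on $F_-$. The jets of order $2N-1$ of the prescribed path correspond bijectively to the points of phase space.

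This diffusion thus has smooth transition densities with full support. With a fixed positive probability, no jump occurs before time $1$. So every invariant probability measure dominates a measure whose density is positive on a dense open set, which proves the claim. The positive and negative parts of an invariant signed measure are invariant. Hence there is at most one invariant signed measure of mass one, and it is positive.

Let $\mathcal V$ be the closure of $\cC$ for the norm $(\|f\|^2+\cE(f))^{1/2}$. We have $\|(\partial_{p_x}^*)^2f\|_{-1}\lesssim\|\partial^*_{p_x}f\|\lesssim\|f\|_{\mathcal V}$ for $x\in F$. By Proposition~\ref{pr:res},
\[
Mf=\gamma_0(P^*)^{-1}\sum_{x\in F_+}(\partial_{p_x}^*)^2f
\]
extends to a bounded operator on $\mathcal V$. For small $|\delta|$, put $f_\delta=(1-\delta M)^{-1}1$. This function has mean one, and $\langle f_\delta,L_{N,\delta}g\rangle=0$ for all $g\in\cC$. The semigroup preserves $\cC$, so $f_\delta\mu_N$ is invariant. Finally $u=M1$.
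\end{proof}

Thus $\theta_x=\langle u,p_x^2\rangle$. Set
\[
\tilde u=u-\Phi[\theta],\qquad h=P^*\tilde u,\qquad\varphi_x=\frac{x_1-1}{N-1}.
\]

\begin{proposition}\label{pr:apriori}
The function $\tilde u$ is centred and orthogonal to every $p_x^2$. Moreover $\|\tilde u\|^2\lesssim N^d$ and
\[
\cE(\tilde u)+\|h\|^2+\|h\|_{-1}^2+\sum_{x,i}|d_i\theta_x|^2+\sum_{x\in F}|\theta_x-\varphi_x|^2\lesssim N^{d-2}.
\]
\end{proposition}

\begin{proof}
The first assertion follows from the definitions. By \eqref{LPhi}, for any $\psi$,
\begin{equation}\label{h}
T^2P^*(u-\Phi[\psi])=-\sum_{x,i}d_i\psi_x\,\tau_x\hat\jmath^{\,i}+\gamma_0\sum_{x\in F}(\varphi_x-\psi_x)(p_x^2-T).
\end{equation}
Take $\psi=\varphi$. By \eqref{source} and Proposition~\ref{pr:res}, the function $v=u-\Phi[\varphi]$ satisfies $\cE(v)\lesssim N^{d-2}$. Now $\theta_x-\varphi_x=\langle v,p_x^2\rangle$. Its increment along a bond $b$ is $\lesssim\|D_bv\|$, and its value at $x\in F$ is $\lesssim\|\partial_{p_x}v\|$. This gives the bounds on $\theta$. The other bounds follow in the same way from \eqref{h} with $\psi=\theta$.
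\end{proof}

\section{A logarithmic spectral truncation}\label{s:trunc}

We wish to test the equation for $\tilde u$ against the correctors $g_N$, and must first localize them. In Varadhan's method \cite{Va} this is done by conditional expectations. Their commutator with $A$ contains derivatives in $p$, which $\cE$ does not control. We use instead the logarithm of an elliptic operator. That such a logarithm has bounded commutators is a phenomenon known from interpolation theory \cite{RW}.

Fix $X\in(0,1)^d$ and $r>0$ such that the closed ball of centre $X$ and radius $10r$ lies in $(0,1)^d$. Constants may now depend on $r$, and $N$ is large. Put
\[
\ell=rN,\qquad B_k=B(NX,k\ell),\qquad B=B_7,\qquad w_x=\exp\big(a\min(|x-NX|,5\ell)\big).
\]
On $L^2(\mu_N)$ define
\begin{equation}\label{K}
\cN=\sum_{x\in\Lambda}w_x\nabla_x^*\nabla_x,\qquad
K=\frac1{a\ell}\int_{e^{a\ell}}^{e^{2a\ell}}(\cN+\lambda)^{-1}\,d\lambda .
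\end{equation}
The operator $K$ is a self-adjoint contraction which fixes the constants, and
\begin{equation}\label{Ksmall}
\|\cN K\|\le e^{2a\ell},\qquad\sum_{x\notin B_5}\|\nabla_xKf\|^2\le e^{-3a\ell}\|f\|^2 .
\end{equation}
By convexity, the diffusion generated by $-\cN$ has a contracting flow. Its derivatives and moments are bounded uniformly in time, so the resolvents in \eqref{K} preserve $\cC$. The computations below are made on $\cC$ and extended by closure.

\subsection{Commutator estimates}

Write $\cE_B(v)=\frac12\sum_{\alpha\subset B}\gamma_\alpha\|D_\alpha v\|^2$.

\begin{proposition}\label{pr:comm}
The commutator $[L_N^*,K]$ is bounded. For $\phi$ in the domain of $L_N^*$ and any $\cF_B$-measurable $v\in L^2(\mu_N)$,
\begin{align}
|\langle v,[L_N^*,K]\phi\rangle|&\lesssim N^{-1}\big(\|v\|\,\cE(\phi)^{1/2}+\|\phi\|\,\cE_B(v)^{1/2}\big),\label{c1}\\
\cE(Kv)&\lesssim\cE_B(v)+N^{-2}\|v\|^2 .\label{c2}
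\end{align}
\end{proposition}

\begin{proof}
The flips and the bath operators commute with $\cN$. Let $Q$ be either $A$, or $\sum_b\epsilon_bs_b$ with arbitrary signs $\epsilon_b$. We claim that
\begin{equation}\label{form}
|\langle g,[Q,\cN]f\rangle|\lesssim\|\cN^{1/2}g\|\,\|\cN^{1/2}f\| .
\end{equation}
Since $A$ is antisymmetric,
\[
\langle g,[A,\cN]f\rangle=-\sum_xw_x\big(\langle[\nabla_x,A]g,\nabla_xf\rangle+\langle\nabla_xg,[\nabla_x,A]f\rangle\big).
\]
Neighbouring weights are comparable, so \eqref{comm} gives \eqref{form}. For $b=\{x,y\}$ we have $[s_b,\cN]=(w_x-w_y)[s_b,\partial_{p_x}^*\partial_{p_x}]$. The form of this operator is bounded by $Cw_x\sum_{z,z'\in b}\|\partial_{p_z}g\|\|\partial_{p_{z'}}f\|$, and summation over $b$ gives \eqref{form} again.

Now use
\[
[Q,(\cN+\lambda)^{-1}]=-(\cN+\lambda)^{-1}[Q,\cN](\cN+\lambda)^{-1},\qquad\int_0^\infty\cN(\cN+\lambda)^{-2}\,d\lambda\le1 .
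\]
By Cauchy--Schwarz, $\|[Q,K]\|\lesssim1/\ell$. Averaging over independent signs $\epsilon_b$, we obtain
\begin{equation}\label{bounded}
\|[A,K]\|\lesssim N^{-1},\qquad\sum_b\|[s_b,K]f\|^2\lesssim N^{-2}\|f\|^2 .
\end{equation}

The operator $[A,K]$ anticommutes with $\cR$. Therefore
\[
\langle v,[A,K]\phi\rangle=\langle v^+,[A,K]\phi^-\rangle+\langle v^-,[A,K]\phi^+\rangle ,
\]
and \eqref{odd} bounds this by the right side of \eqref{c1}. For the exchanges, $[s_b,K]=0$ unless $b\subset B$. From $D_b^2=-2D_b$ we get
\[
[D_b,K]=-\tfrac12\big(D_b[s_b,K]+[s_b,K]D_b\big).
\]
With \eqref{bounded}, this proves \eqref{c1}.

For \eqref{c2}, use $\|D_\alpha Kv\|\le\|D_\alpha v\|+\|[s_\alpha,K]v\|$ when $\alpha\subset B$. The other terms of $\cE(Kv)$ are exponentially small by \eqref{odd} and \eqref{Ksmall}.
\end{proof}

\subsection{Action on local functions}

On a fixed local function, $K$ acts as a spatial cutoff. Define
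\[
\chi_x=\chi\big(|x-NX|/\ell\big),\qquad\chi(t)=\min\big(1,(2-t)_+\big),\qquad[k]_x^2=\sum_{y\in\Lambda}e^{a|y-x|}\|\nabla_yk\|^2 .
\]

\begin{proposition}\label{pr:loc}
For $f\in\cC$ and $x\in B_6$, we have $[(K-\chi_x)\tau_xf]_x\le C_f/N$.
\end{proposition}

\begin{proof}
Let $k=(\cN+\lambda)^{-1}\psi$ with $\psi\in\cC$. Differentiation gives
\[
(\cN+\lambda)\nabla_yk+T^{-1}\sum_z(\nabla_y\nabla_zH)\,w_z\nabla_zk=\nabla_y\psi .
\]
Pair this with $\omega_yw_y\nabla_yk$, where $\omega_y=e^{3a|y-x|}$, and sum over $y$. By \eqref{CT} and Cauchy--Schwarz,
\[
\sum_y\omega_yw_y(\lambda+w_y)\|\nabla_yk\|^2\lesssim\sum_y\frac{\omega_yw_y}{\lambda+w_y}\|\nabla_y\psi\|^2 .
\]
Since $|\log(w_y/w_x)|\le a|y-x|$, it follows that
\[
[k]_x^2\lesssim(\lambda+w_x)^{-2}\sum_ye^{4a|y-x|}\|\nabla_y\psi\|^2 .
\]
Apply this with $\psi=\lambda\tau_xf$ when $\lambda\le w_x$, and with $\psi=-\cN\tau_xf$ when $\lambda>w_x$. In both cases
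\[
\big[\big(\lambda(\cN+\lambda)^{-1}-\mathbf 1_{\lambda>w_x}\big)\tau_xf\big]_x\le C_f\min(\lambda/w_x,\,w_x/\lambda).
\]
Integrate against $d\lambda/(a\ell\lambda)$ over $[e^{a\ell},e^{2a\ell}]$. The indicator integrates to $\chi_x$, and the right side to at most $2C_f/(a\ell)$.
\end{proof}

\subsection{Comparison with the infinite crystal}

Let $E_B$ and $E_B^\mu$ be the conditional expectations on $\cF_B$ for $\mu_N$ and $\mu$. Let $\rho$ be as in Lemma~\ref{le:gibbs}~\textbf{iii)}, where now $R\ge2\ell$. The map $\cI\phi=\rho^{1/2}E_B\phi$ is a contraction from $L^2(\mu_N)$ to $L^2(\mu)$. For $g\in\cC$, define an $\cF_B$-measurable function by
\[
v_g=\rho^{-1/2}\sum_{x\in\mathbb Z^d}E_B^\mu\big[\tau_xg-\mu(g)\big],\qquad\text{so that}\qquad\langle v_g,\phi\rangle=\lla g,\cI\phi\rra .
\]
The series converges in $L^2(\mu_N)$ by Lemma~\ref{le:gibbs}~\textbf{i)}.

\begin{proposition}\label{pr:transfer}
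Let $\phi$ be centred and in the domain of $L_N^*$. There is $c>0$ such that, for $g,f\in\cC$,
\begin{gather}
\|v_g\|\lesssim N^{d/2}\|g\|_\cH,\qquad\cE_B(v_g)\lesssim N^d|g|_1^2,\label{t1}\\
|\langle v_{Lg},K\phi\rangle-\langle v_g,L_N^*K\phi\rangle|\lesssim e^{-cN}\|g\|_\cH\|\phi\|,\label{t2}\\
\Big|\langle v_f,K\phi\rangle-\sum_{x\in B_6}\langle\tau_xf,K\phi\rangle\Big|\le C_fe^{-cN}\|\phi\| .\label{t3}
\end{gather}
The constants in \eqref{t1} and \eqref{t2} do not depend on $g$ or on its support.
\end{proposition}

\begin{proof}
\textbf{1)} The first bound in \eqref{t1} follows from \eqref{Hnorm}. The second holds because $D_\alpha v_g=\rho^{-1/2}E_B^\mu[D_\alpha\Gamma_g]$ for $\alpha\subset B$.

\textbf{2)} We may take $\phi\in\cC$, since $[L_N^*,K]$ is bounded. Put $\psi=K\phi$ and $L^*=-A+S$. We claim that
\begin{equation}\label{inter}
\|L^*\cI\psi-\cI L_N^*\psi\|_{L^2(\mu)}\lesssim N^Ce^{-a\ell/2}\|\phi\| .
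\end{equation}
Integration by parts gives $\lla Lg,\cI\psi\rra=\lla g,L^*\cI\psi\rra$, so \eqref{inter} and \eqref{Hnorm} imply \eqref{t2}.

The operators $D_\alpha$ with $\alpha\subset B$ commute with $\cI$. For the other $\alpha$, both $D_\alpha\psi$ and $D_\alpha\cI\psi$ have norm $\lesssim e^{-3a\ell/2}\|\phi\|$, by \eqref{odd} and \eqref{Ksmall}. The bath terms are annihilated by $E_B$.

It remains to treat $A$. For $x\in B$ put
\[
Z_x=\partial_{q_x}H-E_B\partial_{q_x}H,\qquad Z_x^\mu=\partial_{q_x}H-E_B^\mu\partial_{q_x}H .
\]
These functions vanish unless $x$ is on the inner boundary of $B$, and their conditional variances given $\cF_B$ are bounded. On $\cF_B$-measurable functions, $A$ is the Liouville operator of the marginal measure minus $\sum_xZ_x\partial_{p_x}$. The same holds for $\mu$ with $Z_x^\mu$. The two marginal Hamiltonians differ by $T\log\rho$. Using these identities and the adjoint of the first one, we find
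\[
A\cI\psi-\cI A\psi=\rho^{1/2}\sum_{x\in B}\Big\{\partial_{q_x}\!\log\rho\;E_B\Big[\Big(\frac{p_x}2-T\partial_{p_x}\Big)\psi\Big]-Z_x^\mu E_B[\partial_{p_x}\psi]-E_B[Z_x\,\partial_{p_x}^*\psi]\Big\}.
\]

We estimate the three terms in $L^2(\mu)$. The position part and the momentum part of $\cN$ are nonnegative and commute, and $w_x\ge1$.
\begin{itemize}
\item By Lemma~\ref{le:gibbs}~\textbf{iii)} and \eqref{unc}, the first term has norm $\lesssim N^Ce^{-2m\ell}\|(1+\cN)\psi\|$.
\item The second has norm $\lesssim\|\partial_{p_x}\psi\|\le e^{-3a\ell/2}\|\phi\|$.
\item By the conditional Poincar\'e inequality, the third has norm
\[
\lesssim\Big(\sum_{y\notin B}\|\partial_{q_y}\partial_{p_x}^*\psi\|^2\Big)^{1/2}\lesssim e^{-5a\ell/2}\|(1+\cN)\psi\| .
\]
\end{itemize}
Since $\|\cN\psi\|\le e^{2a\ell}\|\phi\|$ and $2a\le m$, this proves \eqref{inter}.

\textbf{3)} We may assume $\mu(f)=0$. The function $\psi'=E[\psi|\cF_{B_5}]$ is centred for $\mu_N$. By the conditional Poincar\'e inequality and \eqref{Ksmall}, $\|\psi-\psi'\|\lesssim e^{-3a\ell/2}\|\phi\|$. So it suffices to prove \eqref{t3} with $\psi'$ in place of $K\phi$. The $x$-th term of $\langle v_f,\psi'\rangle$ is
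\[
\Cov_\mu(\tau_xf,\rho^{1/2}\psi')=\langle\rho^{-1/2}E_B^\mu\tau_xf,\psi'\rangle .
\]

The terms with $x\notin B_8$ have an exponentially small sum, by Lemma~\ref{le:gibbs}~\textbf{i)} for $\mu$.

Let $x\in B_8\setminus B_6$. By the Markov property, $\rho^{-1/2}E_B^\mu\tau_xf$ depends only on sites at distance at least $\ell/2$ from $B_5$. Its norm is at most $C_f$. These terms are exponentially small by Lemma~\ref{le:gibbs}~\textbf{i)} for $\mu_N$.

Let $x\in B_6$. Then $E_B^\mu\tau_xf=\tau_xf$. Split according to whether $|\tau_xf|\le t$, and use the fourth moments of $\tau_xf$ under both measures. This gives
\[
\|(\rho^{-1/2}-1)\tau_xf\|=\|(1-\rho^{1/2})\tau_xf\|_{L^2(\mu)}\le t\,\|1-\rho^{1/2}\|_{L^2(\mu)}+C_f/t ,
\]
which is exponentially small for $t=e^{m\ell}$.
\end{proof}

\section{Consequences for the stationary state}\label{s:cons}

Statements \textbf{b)} and \textbf{c)} of Theorem~\ref{th:main} will follow from two propositions. The first says that $\tilde u$ is invisible to local observables. The second identifies the current, which is smaller by a factor $1/N$.

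\begin{proposition}\label{pr:le}
Let $\Omega\subset(0,1)^d$ be compact.
\begin{description}
\item[i)] For every $f\in\cC$, $\ \sum_{x\in N\Omega}\langle\tilde u,\tau_xf\rangle^2=o(N^d)$.
\item[ii)] Uniformly over all families $(k_x)$ with $[k_x]_x\le1$, $\ \sum_{x\in N\Omega}\langle\tilde u,k_x\rangle=o(N^d)$.
\end{description}
\end{proposition}

\begin{proposition}\label{pr:cur}
For $X$, $r$ and $\chi_x$ as in Section~\ref{s:trunc}, and $1\le i\le d$,
\[
\sum_x\chi_x\Big(\langle u,\tau_xj^i\rangle+\frac{\sigma}{T^2}\,d_i\theta_x\Big)=o(N^{d-1}).
\]
\end{proposition}

\subsection{Local equilibrium}

The argument is a linear analogue of the classification of stationary measures by Fritz, Funaki and Lebowitz \cite{FFL}.

\begin{proof}[Proof of Proposition~\ref{pr:le}]
Call $f\in\cC$ \emph{negligible} if it satisfies \textbf{i)} for every $\Omega$. Negligible functions form a vector space which contains the constants. We use Proposition~\ref{pr:apriori} throughout, and $f$ denotes an arbitrary element of $\cC$.

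\textbf{1)} We have $\sum_x\langle\tilde u,\tau_xD_\alpha f\rangle^2\le C_f\,\cE(\tilde u)$, so $D_\alpha f$ is negligible. In particular, so is any function which is odd in some momentum. Moreover $\langle\tilde u,\tau_xLf\rangle=-\langle h,\tau_xf\rangle$. Thus $Lf$ is negligible by \eqref{bessel}, and so is $Af$.

Let $f'$ be the component of $f$ which is odd in $p_x$ and even in all other momenta. The operator $A_y$ changes the parity in $p_y$ only. Hence $A_x(f-f')$ and $(A-A_x)f'$ are sums of functions which are odd in some momentum. It follows that $A_xf$ is negligible.

\textbf{2)} Put $Y_{xy}=p_x\partial_{p_y}-p_y\partial_{p_x}$. For neighbouring sites, $[A_x,A_y]=V''(q_y-q_x)Y_{xy}$. Applying this to $f/V''\in\cC$ shows that $Y_{xy}f$ is negligible. By conjugation with a product of exchanges, the same holds for all $x\ne y$.

\textbf{3)} Let $G=\partial_{p_x}f$, and let $D$ be a finite set containing $x$ and the sites on which $f$ depends. For $y\notin D$,
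\[
T\partial_{p_x}^*f=Y_{xy}(p_yf)+(p_y^2-T)G .
\]
Average over $y\in I=\{kn_1:n<k\le2n\}$, with $n$ large. Since $\tilde u$ is orthogonal to every $p_y^2-T$, the translate by $z$ of the averaged last term may be replaced by
\[
F_z=\frac1n\sum_{y\in I}(p_{y+z}^2-T)\big(\tau_zG-\mu_N(\tau_zG)\big).
\]
Expand $\langle F_z,F_{z'}\rangle$ as a sum over $y,y'\in I$. A term vanishes unless $y+z=y'+z'$, or both $y+z\in D+z'$ and $y'+z'\in D+z$. The second case implies $y+y'\in D+D$, which is impossible for large $n$. In the first case, which occurs for at most $n$ pairs, the term equals $2T^2n^{-2}\Cov(\tau_zG,\tau_{z'}G)$.

Thus $|\langle F_z,F_{z'}\rangle|\le C_fn^{-1}e^{-m|z-z'|}$, and $\sum_z\langle\tilde u,F_z\rangle^2\le C_fN^d/n$. As $n$ is arbitrary, $\partial_{p_x}^*f$ is negligible. Next,
\[
A_x=T(\partial_{p_x}^*\partial_{q_x}-\partial_{q_x}^*\partial_{p_x}),
\]
and $\partial_{p_x}$ maps $\cC$ onto $\cC$. So $\partial_{q_x}^*f$ is negligible too.

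\textbf{4)} Let $Q_t$ be the semigroup generated by $-\sum_{y\in B(0,n)}\nabla_y^*\nabla_y$, with the outer variables frozen. It preserves $\cC$, and $f-Q_tf$ is negligible by Step 3. The conditional variance of $Q_tf$ given the outer variables decays like $e^{-ct}$. Its conditional mean is that of $f$, whose derivatives have norm at most $C_fe^{-mn}$ by \eqref{HS}. Hence \eqref{bessel} gives
\[
\limsup_{N\to\infty}N^{-d}\sum_{x\in N\Omega}\langle\tilde u,\tau_xf\rangle^2\le C_f\,n^d\big(e^{-ct}+n^de^{-2mn}\big).
\]
Let $t\to\infty$ and then $n\to\infty$. This proves \textbf{i)}.

\textbf{5)} For \textbf{ii)}, we may assume that each $k_x$ is centred. Put $k_x^n=E[k_x|\cF_{B(x,n)}]$. The conditional Poincar\'e inequality gives $\|k_x-k_x^n\|\lesssim e^{-an/2}$. Apply Lemma~\ref{le:gibbs}~\textbf{ii)} to the differences $k_x^{n'+1}-k_x^{n'}$, and sum over $n'\ge n$. We get
\[
\Big|\sum_{x\in N\Omega}\langle\tilde u,k_x-k_x^n\rangle\Big|\lesssim N^de^{-an/4}.
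\]

Now fix $n$. The derivative of $k_x^n$ is
\[
\nabla_yk_x^n=E[\nabla_yk_x|\cF_{B(x,n)}]-T^{-1}\Cov(k_x,\nabla_yH|\cF_{B(x,n)}).
\]
So $k_x^n$ is bounded in $H^1$ of the marginal on $B(x,n)$, uniformly in $x$ and $N$. These marginals have densities between two fixed Gaussians, and they satisfy the analogue of \eqref{unc} in all variables. The $L^2$ tails of the functions $k_x^n$ are therefore uniformly small.

By Rellich's theorem, for each $\eta>0$ there is a finite set $\mathcal G$ of smooth compactly supported functions of the variables in $B(0,n)$, independent of $N$, such that each $k_x^n$ is within $\eta$ of some $\tau_xf$ with $f\in\mathcal G$. Lemma~\ref{le:gibbs}~\textbf{ii)} then gives
\[
\Big|\sum_{x\in N\Omega}\langle\tilde u,k_x^n\rangle\Big|\le\sum_{f\in\mathcal G}\sum_{x\in N\Omega}|\langle\tilde u,\tau_xf\rangle|+Cn^{d/2}\eta N^d .
\]
The double sum is $o(N^d)$ by \textbf{i)}. Let $N\to\infty$, then $\eta\to0$, and then $n\to\infty$.
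\end{proof}

\subsection{Identification of the current}

\begin{proof}[Proof of Proposition~\ref{pr:cur}]
Fix $\varepsilon>0$, and let $g_N$ be the sequence of Proposition~\ref{pr:GK}. Choose a fixed $g=g_{N_0}$ such that
\[
|g_N-g|_1\le\varepsilon\quad(N\ge N_0),\qquad|\lla j^l,g\rra-\sigma\mathbf 1_{l=i}|\le\varepsilon .
\]
Put $f=j^i+Lg\in\cC$ and $G=\sum_x\chi_x\tau_xg$. Since $\Phi[\theta]$ is even, $\langle u,\tau_xj^i\rangle=\langle\tilde u,\tau_xj^i\rangle$. Therefore
\begin{equation}\label{split}
\sum_x\chi_x\langle u,\tau_xj^i\rangle=\langle h,G\rangle+\sum_x\chi_x\langle\tilde u,\tau_xf\rangle .
\end{equation}

\textbf{1)} We compute $\langle h,G\rangle$ from \eqref{h} with $\psi=\theta$. The bath terms are orthogonal to $G$. The function $\tau_y\hat\jmath^{\,l}$ has mean zero in $(p_y,p_{y+n_l})$. So $\langle\tau_y\hat\jmath^{\,l},\tau_xg\rangle$ vanishes unless $|x-y|\le C_g$. By Lemma~\ref{le:gibbs}~\textbf{iii)}, it converges uniformly to its value for $\mu$. Moreover $\chi_x$ is $\ell^{-1}$-Lipschitz, and $\hat\jmath^{\,l}=j^l$ in $\cH$. Hence
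\[
\langle\tau_y\hat\jmath^{\,l},G\rangle=\chi_y\lla j^l,g\rra+o(1)
\]
uniformly in $y$. As $\sum_{y,l}|d_l\theta_y|\lesssim N^{d-1}$, we obtain
\begin{equation}\label{mainterm}
\Big|\langle h,G\rangle+\frac\sigma{T^2}\sum_y\chi_y\,d_i\theta_y\Big|\le(C\varepsilon+o(1))N^{d-1}.
\end{equation}

\textbf{2)} It remains to bound the last sum in \eqref{split}. By Proposition~\ref{pr:loc}, the functions $k_x=N(K-\chi_x)\tau_xf$, $x\in B_6$, satisfy $[k_x]_x\le C_f$. Proposition~\ref{pr:le}~\textbf{ii)}, followed by \eqref{t3}, gives
\[
\sum_x\chi_x\langle\tilde u,\tau_xf\rangle=\sum_{x\in B_6}\langle K\tilde u,\tau_xf\rangle+o(N^{d-1})=\langle v_f,K\tilde u\rangle+o(N^{d-1}).
\]
Write $f=(j^i+Lg_N)-L(g_N-g)$. By \eqref{t1} and \eqref{corr}, the first part contributes at most
\[
CN^{d/2}\,\|j^i+Lg_N\|_\cH\,\|\tilde u\|=o(N^{d-1}).
\]

For the second part, put $v=v_{g_N-g}$. By \eqref{t1},
\[
\|v\|=o(N^{1+d/2}),\qquad\cE_B(v)\lesssim\varepsilon^2N^d .
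\]
By \eqref{t2}, this part contributes, up to an exponentially small error,
\[
-\langle v,L_N^*K\tilde u\rangle=\langle Kv,h\rangle-\langle v,[L_N^*,K]\tilde u\rangle .
\]
Propositions~\ref{pr:comm} and \ref{pr:apriori} give
\begin{align*}
|\langle Kv,h\rangle|&\le\cE(Kv)^{1/2}\|h\|_{-1}\le(C\varepsilon+o(1))N^{d-1},\\
|\langle v,[L_N^*,K]\tilde u\rangle|&\lesssim N^{-1}\big(o(N^{1+d/2})\,N^{d/2-1}+N^{d/2}\,\varepsilon N^{d/2}\big)=(\varepsilon+o(1))N^{d-1}.
\end{align*}
Here and in \eqref{mainterm}, the constants in front of $\varepsilon$ do not depend on $g$. Let $N\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:main}]
Regard $\theta_x$, $Nd_i\theta_x$ and $N\langle u,\tau_xj^i\rangle$ as piecewise constant functions of $Y=x/N\in(0,1)^d$. They are bounded in $L^2$ by Proposition~\ref{pr:apriori}. For the last one, this uses
\[
\sum_x\langle\tilde u,\tau_xj^i\rangle^2\lesssim\|\tilde u^-\|^2\lesssim\cE(\tilde u).
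\]
Along a subsequence, $\theta$ converges in $L^2$ to some $\vartheta\in H^1$, with traces $0$ on $\{Y_1=0\}$ and $1$ on $\{Y_1=1\}$. Along the same subsequence, $Nd_i\theta\rightharpoonup\partial_i\vartheta$ and $N\langle u,\tau_xj^i\rangle\rightharpoonup I_i$.

Proposition~\ref{pr:cur} gives
\[
\int\chi(|Y-X|/r)\,\big(I_i+\sigma T^{-2}\partial_i\vartheta\big)(Y)\,dY=0
\]
for every $X$ and all small $r$. By Lebesgue's differentiation theorem, $I=-\sigma T^{-2}\nabla\vartheta$ almost everywhere. Hence $N$ times the first order term of the mean current \eqref{current} converges weakly to $-\kappa\nabla\vartheta$.

Let $\psi$ be smooth on the closed cube and vanish near the two heated faces. Stationarity of $\sum_x\psi(x/N)e_x$ gives, in the limit, $\kappa\int\nabla\vartheta\cdot\nabla\psi=0$. By density we may take $\psi=\vartheta-Y_1$. Since $\kappa>0$ and $\int\partial_1(\vartheta-Y_1)=0$, we get $\vartheta=Y_1$. The whole sequence therefore converges.

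The flux $J_N$ is the average of the mean currents in the direction $n_1$. So $NJ_N'(0)\to-\kappa\int\partial_1\vartheta=-\kappa$. Together with Proposition~\ref{pr:ness}, this proves \textbf{b)}. It also proves the first part of \textbf{c)}. For the second part, write
\[
\langle u,\tau_xf\rangle=\langle\tilde u,\tau_xf\rangle+T^{-2}\sum_y\theta_y\Cov_{\mu_N}(e_y,\tau_xf).
\]
The first term is handled by Proposition~\ref{pr:le}~\textbf{i)}. The covariances decay exponentially in $|x-y|$, and in the bulk they converge to those of $\mu$. The conclusion follows from the convergence of $\theta$ in $L^2$.
\end{proof}

\subsection{The unpinned chain}

\begin{proof}[Proof of Theorem~\ref{th:unp}]
Now $\mu_N$ is a marginal of the product measure $\mu$. We take $\nabla_x=(\partial_{r_x},\partial_{p_x})$, and read $\partial_{q_x}$ as $\partial_{r_{x-1}}-\partial_{r_x}$, omitting the variables that do not exist. In these coordinates the Hessian of $H$ is diagonal, bounded and uniformly positive. So the estimates of Section~\ref{s:frame} hold, with $\rho=1$ and with $r$ in place of $q$ in \eqref{unc}. In Subsection~4.3, we let $\cF_B$ be generated by the momenta in $B$ and the stretches of the bonds contained in $B$. The evenness of $V$ is not needed, since the marginals are fixed and there is only one direction. Two steps require a change.

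\textbf{1)} In Lemma~\ref{le:schur}, the discrete Poincar\'e inequality gives only $\Delta\ge cN^{-2}$. The bounds on $\Pi_\perp A^2g$ and $\lambda Ag$ are unchanged. The others become
\[
\|\zeta\|+\cE(\zeta)^{1/2}+\|S_NAg\|\lesssim N\|\psi\| .
\]
However, $S_NAg$ is odd, so it is paired only with $v^-$. By \eqref{odd} and Lemma~\ref{le:perp},
\[
\|v\|\lesssim N\cE(v)^{1/2}+N\min(\|f\|,\|f\|_{-1}).
\]
This still implies Proposition~\ref{pr:res}.

\textbf{2)} Step 3 of the proof of Proposition~\ref{pr:le} now shows that $(\partial_{r_x}^*-\partial_{r_y}^*)f$ is negligible for all $x,y$. We need the same for $\partial_{r_x}^*f$. If $f$ does not depend on $r_y$, then $\partial_{r_y}^*f=T^{-1}V'(r_y)f$. The averaging argument of that step applies with $V'(r_y)$ in place of $p_y^2-T$, provided that $\langle\tilde u,V'(r_y)\rangle=0$.

To check this, work under $\mu_{N,\delta}$. Stationarity of each $r_x$ shows that the mean of $p_x$ does not depend on $x$. Stationarity of $\sum_xp_x$ shows that this mean is zero. Stationarity of $p_1,p_2,\dots$ then gives $\mu_{N,\delta}(V'(r_y))=0$ for all $y$. Thus $\langle u,V'(r_y)\rangle=0$. Finally $\Cov_\mu(V(r_y),V'(r_y))=T\mu(V'(r_y))=0$, so $\Phi[\theta]$ is also orthogonal to $V'(r_y)$.
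\end{proof}

\end{document}
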